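\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[BiLipschitz homogeneous spaces and manifolds]{BiLipschitz homogeneous spaces of finite volume are manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the biLipschitz version of Hilbert's fifth problem and of the Bing--Borsuk conjecture: to decide when a locally biLipschitz homogeneous metric space is a manifold.

We prove that a locally compact space of this kind, of topological dimension $n$, is a topological $n$-manifold whenever its Hausdorff $n$-measure is $\sigma$-finite. We assume no group action, no bound on the biLipschitz constants, and no local connectivity. The compact spaces carrying such a metric are exactly those homeomorphic to closed Lipschitz manifolds. We also treat the sub-Riemannian case: a locally biLipschitz homogeneous, complete, doubling, geodesic space with unique tangents is a manifold.

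Both results follow from a Reifenberg theorem in which the model is any Carnot group and the multiplicative distortion is arbitrarily large.
\end{abstract}
\maketitle

\section{Introduction}

A recurring principle in geometry is that homogeneity forces regularity. By the solution of Hilbert's fifth problem \cite{MZ}, a finite-dimensional, locally compact, connected and locally connected metric space with transitive isometry group is a manifold. Berestovski\u\i\ \cite{Ber} showed that its distance, if geodesic, is a Finsler--Carnot--Carath\'eodory distance. At the other extreme, Bing and Borsuk \cite{BB} asked whether topologically homogeneous, finite-dimensional absolute neighborhood retracts are manifolds, and proved this in dimensions one and two; see \cite{HR}. Bryant and Ferry have announced counterexamples in high dimensions.

BiLipschitz maps lie between isometries and homeomorphisms. A metric space is \emph{locally biLipschitz homogeneous} if, for any two points $p$ and $q$, some biLipschitz homeomorphism from a neighborhood of $p$ onto a neighborhood of $q$ sends $p$ to $q$. Le Donne \cite{LD1} proposed the study of biLipschitz homogeneity as an analogue of the two problems above. He proved that a geodesic distance on a homogeneous manifold $G/H$ is locally biLipschitz to a sub-Riemannian one when the locally biLipschitz elements of the Lie group $G$ act transitively. Other work deals with curves \cite{Bis}, geodesic surfaces \cite{LD2}, tangents \cite{LD3}, and uniformly biLipschitz groups \cite{Fre}. In these papers a manifold structure is either assumed or obtained from a locally compact group by means of \cite{MZ}. In general no such group is available, because biLipschitz constants multiply under composition.

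Our purpose is to produce the manifold without a group. Some hypothesis on the size of the space is needed. Give $Y=(\mathbb Z/2)^{\mathbb N}$ the distance $2^{-k^2}$, where $k$ is the first place at which two sequences differ. Then $\R^n\times Y$ is isometrically homogeneous, and its topological and Hausdorff dimensions both equal $n$. Thus equality of the two dimensions is not enough. We show that a $\sigma$-finite Hausdorff measure $\Hn$ is enough.

\begin{thm}\label{main}
Let $X$ be a locally compact, locally biLipschitz homogeneous metric space of topological dimension $n\ge1$. If $\Hn$ is $\sigma$-finite on $X$, then $X$ is a topological $n$-manifold without boundary.

Moreover, $X$ is Ahlfors $n$-regular and linearly locally contractible at small scales on compact sets. Every relatively compact open subset has an atlas whose changes of coordinates are biLipschitz and whose charts are bi-H\"older with every exponent less than $1$.
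\end{thm}

In contrast with the Bing--Borsuk problem, local contractibility is here a conclusion. The theorem also determines which compact spaces occur.

\begin{cor}\label{class}
A compact metrizable space of dimension $n\geq 1$ admits a locally biLipschitz homogeneous metric of finite Hausdorff $n$-measure if and only if it is homeomorphic to a closed Lipschitz manifold. For $n\ne4$ these are all the closed topological $n$-manifolds. Some closed topological $4$-manifolds admit no such metric.
\end{cor}

As an example, consider a locally compact subset of $\R^N$. If it is homogeneous under ambient $C^1$ diffeomorphisms, then it is a $C^1$ submanifold \cite{RSS}. The Lipschitz analogue fails for the Cantor set \cite{MR}. By Theorem \ref{main}, a Lipschitz homogeneous set is nevertheless a topological manifold once it has $\sigma$-finite measure in its topological dimension.

Sub-Riemannian manifolds usually have Hausdorff dimension larger than their topological dimension. For them the hypothesis on the measure is replaced by one on the tangents.

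\begin{thm}\label{tangent}
A locally compact, locally biLipschitz homogeneous metric space $(X,d)$ is a topological manifold, with bi-H\"older charts, in each of the following cases.
\begin{enumerate}
\item[(a)] For one point $o$, the spaces $(X,d/r,o)$ converge in the pointed Gromov--Hausdorff sense, as $r\to0$, to a space biLipschitz equivalent to a Carnot group.
\item[(b)] The space is geodesic, carries a doubling measure, and has a unique tangent at each point of a set of positive measure.
\end{enumerate}
\end{thm}

These theorems address the topological half of the problem. They do not assert that the charts are biLipschitz, and they do not cover locally contractible spaces that satisfy none of the hypotheses above.

\subsection{Outline of the proof of Theorem \ref{main}}
\begin{itemize}
\item[Step 1.] Make the biLipschitz constants uniform by a category argument, and deduce that $\Hn$ is Ahlfors regular. The lower bound comes from the width--volume inequality of \cite{LLNR,Pap}.
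\item[Step 2.] Find a rectifiable piece, using a theorem of David and Le Donne \cite{DLD}. Carry one of its density points to every other point. All small balls are then close to biLipschitz images of Euclidean balls.
\item[Step 3.] At each scale, correct the approximate changes of coordinates so that they satisfy the cocycle identity exactly. This uses Sullivan's deformation theorem \cite{Sul,TV1}.
\item[Step 4.] Pass from one scale to a much smaller one, at a cost that does not depend on their ratio.
\item[Step 5.] Show that the resulting coordinates are bi-H\"older and open.
\end{itemize}
Gluing nearby embeddings in boundedly many stages is a classical method \cite{EK,Sie,CC}. Combining it with Sullivan's approximation theorem at a varying, Whitney-type scale is an idea of Tukia and V\"ais\"al\"a \cite{TV2}, which Lukyanenko \cite{Luk} carried to a non-Euclidean setting. They use it to improve a given homeomorphism between manifolds. We use it to construct the manifold.

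\subsection{Organization of the paper}
Steps 3--5 do not involve homogeneity and work for every Carnot group. They prove Theorem \ref{criterion}, which is stated in Section 2. Section 3 compares two approximate charts, Section 4 contains the gluing, and Section 5 completes the proof of Theorem \ref{criterion}. In Section 6 we carry out Steps 1 and 2 and prove Theorems \ref{main} and \ref{tangent}.

\section{A general criterion and its first consequences}

Throughout, $\G$ is a Carnot group of topological dimension $n\ge1$ and step $\ell$, with a left-invariant Carnot--Carath\'eodory distance $d_c$. We identify it with $\R^n$ by exponential coordinates. Euclidean space is the case $\ell=1$. We write $B(p,r)$ for open balls in a metric space $(X,d)$, and $B_c(z,r)$ for closed balls in $(\G,d_c)$.

\begin{defn}
Let $L\ge1$ and $\eps>0$. A ball $B(p,r)$ is \emph{$(L,\eps)$-flat} if there is a map $\phi:B(p,r)\to\G$, not necessarily continuous, such that
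\begin{equation}\label{flat}
L^{-1}d(x,y)-\eps r\le d_c(\phi(x),\phi(y))\le Ld(x,y)+\eps r
\end{equation}
for all $x,y$, and every point of $B_c(\phi(p),r/2L)$ is within $\eps r$ of the image of $\phi$. We call $\eps r$ the \emph{error} of $\phi$.
\end{defn}

\begin{thm}\label{criterion}
For all $\G$ and $L$ there is $\eps_0>0$ with the following property. Let $U$ be an open subset of a locally compact metric space, and let $r_*>0$. Suppose that $B(p,r)$ is $(L,\eps(r))$-flat for all $p\in U$ and $r\le r_*$, where $\eps(r)\le\eps_0$. Then $U$ is a topological $n$-manifold. It has an atlas with biLipschitz changes of coordinates whose charts $F$ satisfy
\begin{equation}\label{holder}
C_\alpha^{-1}d(x,y)^{\ell/\alpha}\le|F(x)-F(y)|\le C_\alpha d(x,y)^\alpha
\end{equation}
for $\alpha=1/2$, and for every $\alpha\in(0,1)$ if $\eps(r)\to0$ as $r\to0$. Moreover, if $K\subset U$ is compact and $t$ is small, then $B(x,t)$ is contractible in $B(x,9L^2t)$ for all $x\in K$.
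\end{thm}

For $\G=\R^n$ and $L=1$, this is essentially the Cheeger--Colding version \cite{CC} of Reifenberg's theorem \cite{Rei}; see also \cite{DT}. In that case the changes of coordinates are nearly isometries and can be averaged. For large $L$, averaging destroys injectivity.

\begin{cor}
Let $X$ be a compact doubling space. Suppose that every pointed Gromov--Hausdorff limit of spaces $(X,d/r_j,p_j)$, with $r_j\to0$, is $L$-biLipschitz equivalent to $\G$. Then $X$ is a closed $n$-manifold.
\end{cor}

\begin{proof}
By Gromov's compactness theorem, all sufficiently small balls are $(L,\eps_0)$-flat.
\end{proof}

We next record two consequences of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{class}]
One direction is Theorem \ref{main}. Conversely, a Lipschitz manifold has a metric for which its charts are locally biLipschitz \cite[Section 3]{LV}, and on a closed manifold this metric has the required properties. Every topological manifold of dimension $n\neq4$ has a Lipschitz structure \cite{Sul}, while some closed topological $4$-manifolds have none \cite{DS}.
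\end{proof}

\begin{cor}
If the space in Theorem \ref{main} is compact and connected, and $n\ge2$, then its distance is biLipschitz equivalent to a geodesic distance.
\end{cor}

\begin{proof}
A closed, connected, orientable $n$-manifold that is Ahlfors $n$-regular and linearly locally contractible supports a Poincar\'e inequality, and so is quasiconvex \cite{Sem}. If $X$ is not orientable, apply this to its orientation cover with a locally isometric lifted metric.
\end{proof}

\section{Two approximate charts differ by a biLipschitz map}

Fix $\G$ and $L$ until the end of Section 5; all constants may depend on them. Extend the scalar product that defines $d_c$ to the Lie algebra $V_1\oplus\dots\oplus V_\ell$, with orthogonal layers. For $s>0$, let $\rho_s$ be the left-invariant Riemannian distance for which $\sum v_j$ has squared norm $\sum s^{2-2j}|v_j|^2$. Then
\begin{equation}\label{rho}
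\rho_s\le\rho_t\le(s/t)^{\ell-1}\rho_s\quad\text{and}\quad\rho_t\le d_c,\qquad\text{for }t\le s.
\end{equation}
The dilation by $1/s$ carries $d_c/s$ and $\rho_s/s$ to $d_c$ and $\rho_1$. Hence there is $c>0$ such that $d_c(z,w)=t$ implies $\rho_t(z,w)\ge ct$, and therefore
\begin{equation}\label{rholower}
\rho_s(z,w)\ge c\min\{1,t/s\}^{\ell-1}t .
\end{equation}
For Theorem \ref{main} alone, all these distances may be taken to be Euclidean.

Flatness passes to smaller balls. Suppose that $\phi$ shows $B(p,r)$ to be $(L,\eps)$-flat and that $8L\eps r\le t\le r$. If $q=p$ or $d(p,q)+t\le r/8L^2$, then $\phi$ shows $B(q,t)$ to be $(L,\eps r/t)$-flat. Indeed, a point of $B_c(\phi(q),t/2L)$ is within $\eps r$ of some $\phi(x)$, and \eqref{flat} gives $d(x,q)<t$.

\begin{defn}
Let $\eta>0$ be small. An \emph{$\eta$-chart at $(p,s)$} is a map into $\G$ whose restriction to $B(p,s/\eta)$ shows this ball to be $(L,\eta^2)$-flat. Its error is thus $\eta s$.

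Let $\phi$ and $\phi'$ be charts defined on $B(p,s/\eta)$. An \emph{$(A,\eta)$-transition from $\phi$ to $\phi'$ at $(p,s)$} is a homeomorphism $\sigma$ of $\G$ that is $A$-biLipschitz for $\rho_s$ on $B_c(\phi(p),s/\eta)$ and satisfies
\begin{equation}\label{trans}
L^{-2}d_c(z,\phi(x))-\eta s\le d_c(\sigma(z),\phi'(x))\le L^2d_c(z,\phi(x))+\eta s
\end{equation}
for all $z$ in that ball and all $x\in B(p,s/\eta)$.
\end{defn}

We write $\kappa(\eta)$ for functions that tend to $0$ with $\eta$. They may change from line to line, but they \emph{never depend on $A$}.

\begin{lem}\label{basic}
The following hold for $\eta$-charts and $(A,\eta)$-transitions, provided that in the conclusions $\eta$ is replaced by $\kappa(\eta)$ and $A$ by a constant depending on $A$.
\begin{enumerate}
\item[(i)] Charts and transitions at $(p,s)$ are also charts and transitions at $(p',s')$, if $d(p,p')/s$, $s/s'$ and $s'/s$ are bounded by a given constant.
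\item[(ii)] Inverses and compositions of transitions are transitions.
\item[(iii)] Two transitions from $\phi$ to $\phi'$ are $\eta s$-close on $B_c(\phi(p),s/\eta)$.
\item[(iv)] If $\sigma$ is a transition and $H$ is an $A$-biLipschitz homeomorphism of $(\G,\rho_s)$ with $d_c(H,\id)\le\eta s$, then $\sigma H$ is a transition.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows by restriction and from \eqref{rho}. Every $z\in B_c(\phi(p),s/2L\eta)$ is within $\eta s$ of some $\phi(y)$, and \eqref{trans} places $\sigma(z)$ within $\kappa(\eta)s$ of $\phi'(y)$. Conversely, this property of $\sigma$, together with \eqref{flat} for both charts, implies \eqref{trans} with $\kappa(\eta)$ in place of $\eta$. This proves (iii), (iv) and the claim about compositions. Finally, $\sigma$ sends the center of $B_c(\phi(p),s/\eta)$ into the connected set $B_c(\phi'(p),s/2L^2\eta)$, and its boundary outside this set. So the image of the first ball contains the second, and there \eqref{trans} can be read backwards.
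\end{proof}

A map that is biLipschitz for $d_c$ need not be so for $\rho_1$. The next lemma bridges this gap.

\begin{lem}\label{approx}
Every biLipschitz homeomorphism $\tau$ of $(\G,d_c)$ is a locally uniform limit of homeomorphisms that are locally biLipschitz for $\rho_1$.
\end{lem}

\begin{proof}
There is nothing to prove if $\G$ is abelian. If $n\ne4$, every homeomorphism of $\R^n$ is such a limit, by Sullivan's approximation theorem \cite{Sul}, \cite[Section 4]{TV1}.

Two groups remain: the product of the Heisenberg group with $\R$, and the Engel group. In both, the graded automorphisms preserve a line $\R T\subset V_1$. It is the intersection of $V_1$ with the center in the first case, and with the centralizer of $V_2$ in the second. By Pansu's theorem \cite{Pan}, $\tau$ is differentiable almost everywhere, with a graded automorphism as differential. So, for almost every left coset of $\exp(\R T)$, the image is a Lipschitz curve almost everywhere tangent to $T$, and lies in a coset. By continuity this holds for all cosets, and likewise for $\tau^{-1}$.

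In smooth coordinates $(u,t)\in\R^3\times\R$ adapted to the cosets, we thus have $\tau(u,t)=(f(u),g(u,t))$. Here $f$ is a homeomorphism of $\R^3$, and $g$ is monotone in $t$, say increasing. Approximate $f$ using the case $n=3$, and replace $g$ by a mollification plus a small positive multiple of $t$. The result is a locally biLipschitz homeomorphism.
\end{proof}

\begin{prop}\label{exist}
For every $\theta>0$ there are $\eta>0$ and $A$ such that any two $\eta$-charts at $(p,s)$ are joined by an $(A,\theta)$-transition.
\end{prop}

\begin{proof}
Otherwise there are $1/j$-charts $\phi_j,\phi_j'$ at points $p_j$ of some spaces, with no $(j,\theta)$-transition. By dilating and translating, assume that $s=1$ and that $\phi_j(p_j)=\phi_j'(p_j)$ is the identity $e$. Choose $\psi_j$ on $B_c(e,j/2L)$ with $d_c(\phi_j\psi_j,\id)\le1/j$. The maps $\phi_j'\psi_j$ are $L^2$-biLipschitz and fix $e$, up to additive errors tending to $0$. So a subsequence converges locally uniformly to an $L^2$-biLipschitz embedding $\tau$ of $(\G,d_c)$ into itself. Its image is closed, and open by invariance of domain, so $\tau$ is onto. Also $d_c(\tau\phi_j,\phi_j')\to0$ uniformly on $B(p_j,1/\theta)$.

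Take $\sigma$ from Lemma \ref{approx} with $d_c(\sigma,\tau)\le\theta/2$ on $B_c(e,1/\theta)$. For large $j$ it is a $(j,\theta)$-transition, a contradiction.
\end{proof}

\section{The construction of exact changes of coordinates}

We use Sullivan's deformation theorem \cite{Sul}, in the quantitative form due to Tukia and V\"ais\"al\"a \cite[Section 3]{TV1}; see also \cite[Section 6]{Ala}. It holds in every dimension.

\begin{thm}[Sullivan, Tukia--V\"ais\"al\"a]\label{sullivan}
Let $O\subset\R^n$ be open and $K\subset O$ compact. For every $\theta>0$ there is $\eta>0$, and then for every $A$ there is $A'$, with the following property. If $h:O\to\R^n$ is a locally $A$-biLipschitz embedding with $|h-\id|\le\eta$, then there is an $A'$-biLipschitz homeomorphism $H$ of $\R^n$ such that $H=h$ on $K$, $H=\id$ outside $O$, and $|H-\id|\le\theta$.
\end{thm}

Write $W^\beta$ for the open $\beta$-neighborhood of a set $W$ in $(\G,d_c)$.

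\begin{lem}\label{extend}
Fix $T,\beta>0$, and let $W\subset B_c(e,T)$. Let $h:W^{\beta/2}\to\G$ be an embedding, locally $A$-biLipschitz for $\rho_1$, with $d_c(h,\id)\le\eta$ and $\eta$ small. Then $h$ agrees on $W^{\beta/4}$ with an $A'$-biLipschitz homeomorphism $H$ of $(\G,\rho_1)$ such that $d_c(H,\id)\le\kappa(\eta)$. Neither $A'$ nor $\kappa$ depends on $W$.
\end{lem}

\begin{proof}
Fix a finite cover of $B_c(e,T+\beta)$ by closed balls of radius $\beta/20$. Let $K$ be the union of those that meet $W^{\beta/4}$, and $O\subset W^{\beta/2}$ the union of the concentric open balls of twice the radius. Only finitely many pairs $(K,O)$ arise. On bounded sets, the Euclidean distance is biLipschitz equivalent to $\rho_1$ and uniformly equivalent to $d_c$. So Theorem \ref{sullivan} applies.
\end{proof}

The scale will now depend on the point. Let $s:U\to(0,\infty)$ be a function. Two points are \emph{$R$-close} if $d(p,q)\le R\max\{s(p),s(q)\}$. A \emph{family of $\eta$-charts at scale $s$} consists of points $p_i\in U$, for $i\in I$, possibly repeated, and $\eta$-charts $\phi_i$ at $(p_i,s_i)$, where $s_i=s(p_i)$. Indices are $R$-close when their points are.

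\begin{defn}
An \emph{$R$-cocycle with constants $(A,\eta)$} on such a family assigns to each pair of $R$-close indices an $(A,\eta)$-transition $\sigma_{ji}$ from $\phi_i$ to $\phi_j$ at $(p_i,s_i)$. We require that $\sigma_{ii}=\id$, that $\sigma_{ij}=\sigma_{ji}^{-1}$, and that
\begin{equation}\label{cocycle}
\sigma_{kj}\sigma_{ji}=\sigma_{ki}
\end{equation}
on $B_c(\phi_i(p_i),Rs_i)$ whenever $i,j,k$ are pairwise $R$-close.
\end{defn}

The following proposition serves both to construct cocycles and to compare two of them.

\begin{prop}\label{glue}
For every $R\ge1$ there is $R'\ge10R$ such that for every small $\theta>0$ there is $\eta>0$, and then for every $A$ there is $A'$, with the following property. Let $s$ be $1/R'$-Lipschitz, and let $I=I_0\sqcup I_1\sqcup I_2$ index a family of $\eta$-charts at scale $s$. Suppose that $I_1$ and $I_2$ each carry an $R'$-cocycle with constants $(A,\eta)$. Then $I$ carries an $R$-cocycle with constants $(A',\theta)$ whose transitions within $I_1$, and within $I_2$, are the given ones.
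\end{prop}

\begin{proof}
Put $R_1=100LR$ and $R'=100LR_1$. The scales $s_i$ compared in any one formula below then differ by a factor of at most $2$. Let $\eta'$ be small. By Lemma \ref{basic} and Proposition \ref{exist}, we can take $\eta\le\eta'$ so that any two $3R_1$-close indices are joined by an $(A_0,\eta')$-transition, where $A_0$ depends on $\eta'$ and $R$.

We abbreviate $\kappa(\eta')$ to $\kappa$. The number of steps in the construction will be bounded in terms of $R$. So all final errors will be at most $\kappa\le\theta$ if $\eta'$ is small, and all biLipschitz constants will be bounded in terms of $A$, $R$ and $\eta'$.

\smallskip\noindent\emph{A colored net.}
In each of $I_0,I_1,I_2$ choose a maximal subset in which no two elements are $1$-close, and let $J$ be the union of these three subsets. Call distinct elements of $J$ \emph{neighbors} if they are $3R_1$-close. The chart $\phi_i$ sends the points of the neighbors of $i$ from one subset to an $s_i/4L$-separated set in a ball of radius $10LR_1s_i$. So the number of neighbors is bounded. Color $J$ with colors $1,\dots,N_1$, where $N_1=N_1(R)$, so that neighbors have different colors.

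We first define $\sigma_{ji}$ for neighbors. For $t\le R_1+1$ let
\[
B_{ijk}(t)=B(p_i,ts_i)\cap B(p_j,ts_j)\cap B(p_k,ts_k).
\]
We maintain the following property, with $t$ decreasing.
\begin{itemize}
\item[$(*_t)$] Whenever the transitions among $i,j,k\in J$ have been defined, \eqref{cocycle} holds at all points within $\eta s_i$ of $\phi_i(B_{ijk}(t))$.
\end{itemize}
The given transitions satisfy $(*_{R_1+1})$. Put $\gamma=1/(2N_1^2)$ and $\beta=\gamma/4L$. By the definition of a chart, we have the following.
\begin{itemize}
\item[$(**)$] A point within $\beta s_i$ of $\phi_i(B_{ijk}(t-\gamma))$ is within $\eta s_i$ of some $\phi_i(y)$, and every such $y\in B(p_i,s_i/\eta)$ lies in $B_{ijk}(t)$.
\end{itemize}

\smallskip\noindent\emph{The inductive step.}
We treat the pairs of colors $\mu<\nu$ in order of increasing $\nu$, and for equal $\nu$ in order of increasing $\mu$. Assume $(*_t)$. Let $i,j$ be neighbors of colors $\mu,\nu$ for which $\sigma_{ji}$ was not given. Normalize so that $s_i=1$ and $\phi_i(p_i)=e$.

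Let $P$ be the set of common neighbors $k$ for which $\sigma_{jk}$ and $\sigma_{ki}$ are already defined. Every $k\in P$ has color less than $\nu$. Indeed, otherwise both transitions were given at the start, so that $i,j,k$ all lie in $I_1$ or all lie in $I_2$, and $\sigma_{ji}$ was given too. Hence the transition between any two neighbors in $P$ is already defined.

Let $W_k=\phi_i(B_{ijk}(t-2\gamma))$ and $W=\bigcup_{k\in P}W_k$. We claim that the formula
\[
f=\sigma_{jk}\sigma_{ki}\quad\text{on }W_k^\beta
\]
defines a map on $W^\beta$. Let $z\in W_k^\beta\cap W_l^\beta$ with $k\neq l$. By $(**)$, the point $z$ is within $\eta$ of some $\phi_i(y)$ with $y\in B_{ijk}(t-\gamma)\cap B_{ijl}(t-\gamma)$. In particular $k$ and $l$ are neighbors. The point $\sigma_{li}(z)$ is within $\kappa$ of $\phi_l(y)$. So $(*_t)$ and $(**)$ give
\[
\sigma_{jk}\sigma_{ki}(z)=\sigma_{jk}\sigma_{kl}\sigma_{li}(z)=\sigma_{jl}\sigma_{li}(z),
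\]
as claimed.

Let $\tau$ be an $(A_0,\eta')$-transition from $\phi_i$ to $\phi_j$, and put $h=\tau^{-1}f$. By Lemma \ref{basic}, $h$ is locally biLipschitz for $\rho_1$, with a controlled constant, and $d_c(h,\id)\le\kappa$. Two points of $W^{\beta/2}$ with the same image are at distance at most $2\kappa<\beta/2$. They therefore lie in one set $W_k^\beta$, on which $h$ is injective. So $h$ is an embedding of $W^{\beta/2}$. Take $H$ from Lemma \ref{extend}, with $H=\id$ if $W$ is empty, and set
\[
\sigma_{ji}=\tau H,\qquad\sigma_{ij}=\sigma_{ji}^{-1}.
\]
These are transitions by Lemma \ref{basic}, and $\sigma_{ji}=\sigma_{jk}\sigma_{ki}$ on $W_k^{\beta/4}$.

If $x\in B_{ijk}(t-2\gamma)$, then $\sigma_{ij}$ and $\sigma_{ik}$ carry the points within $2\eta$ of $\phi_j(x)$ and $\phi_k(x)$, respectively, into $W_k^{\beta/4}$. This gives the identity required by $(*_{t-2\gamma})$ for all six orderings of $i,j,k$. Three pairwise neighbors include at most one pair of colors $\mu,\nu$, so all such pairs can be treated at once. After fewer than $N_1^2$ steps, all transitions between neighbors are defined and $(*_{R_1})$ holds.

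\smallskip\noindent\emph{From the net to all indices.}
For $i\in I$ choose a $1$-close index $\bar\imath\in J$ in the same part of $I$, with $\bar\imath=i$ if $i\in J$. For $i\in I_0\setminus J$, choose an $(A_0,\eta')$-transition $\sigma_{\bar\imath i}$, and let $\sigma_{i\bar\imath}$ be its inverse. For $R$-close $i,j$ consider
\begin{equation}\label{spread}
\sigma_{j\bar\jmath}\,\sigma_{\bar\jmath\bar\imath}\,\sigma_{\bar\imath i}.
\end{equation}
If $i,j$ both lie in $I_1$ or both lie in $I_2$, this map agrees with the given $\sigma_{ji}$ on $B_c(\phi_i(p_i),20L^2Rs_i)$ near the points $\phi_i(x)$ with $d(x,p_i)\le10LRs_i$, and we keep the given map. Otherwise we define $\sigma_{ji}$ by \eqref{spread}.

Let $i,j,k$ be pairwise $R$-close and $z\in B_c(\phi_i(p_i),Rs_i)$. Then $z$ is within $\eta s_i$ of some $\phi_i(x)$ with $d(x,p_i)\le2LRs_i$. So all three transitions in \eqref{cocycle} may be computed by \eqref{spread}. Moreover $x\in B_{\bar\imath\bar\jmath\bar k}(R_1-1)$, and $\sigma_{\bar\imath i}(z)$ is within $\kappa s_i$ of $\phi_{\bar\imath}(x)$. Now \eqref{cocycle} at $z$ follows from $(*_{R_1})$ and $(**)$.
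\end{proof}

\section{Proof of the general criterion}

We want to shrink the scale by a large factor while losing only a fixed biLipschitz constant. We cannot simply ask for more accurate transitions, since the constant in Proposition \ref{exist} may grow with the accuracy. Instead we shrink the scale only where a single chart is in use, so that the transitions are the identity. A bounded number of such moves covers $U$.

\subsection{The constants and the scales}
Let $R'$ be given by Proposition \ref{glue} for $R=1$, and let $R''$ be given by it for $R=R'$. Put $\lambda=1/R''$. Let the integer $N$ exceed the cardinality of every $1/2L$-separated subset of $B_c(e,11L)$, and put
\[
M=(N+1)(2L^2)^{2N},\qquad b=\frac1{10LM}.
\]
The other constants are chosen in the following order.
\begin{itemize}
\item Take $\theta$ so small that $\theta':=2L^2M\theta\le b/100L^2$. One more condition, of the form $\kappa(\theta)\le b$, appears in Lemma \ref{onto}.
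\item Let $\eta_1\le\theta$ be given by Proposition \ref{glue} for the data $(1,\theta)$, and let $\eta_2\le\eta_1$ be given by it for the data $(R',\eta_1)$.
\item Let $A_1$ be the constant $A'$ for the data $(R',\eta_1)$ and $A=1$. Let $C\ge\max\{A_1,L^2\}$ be the constant $A'$ for the data $(1,\theta)$ and $A=A_1$.
\item Put $\delta=\frac12(2^\ell C^2)^{-N}$, $\Lambda=8L^2(3/\lambda+1/\eta_2)$ and $\eps_0=\eta_2\delta/\Lambda$.
\end{itemize}

Let $U$ be as in Theorem \ref{criterion}. Set $r_0=r_*/\Lambda$ and $r_{m+1}=\delta_mr_m$, where
\[
\delta_m=\max\{\Lambda\eps(\Lambda r_m)/\eta_2,\ \delta/(m+1)\}\le\delta .
\]
If $\eps(r)\to0$, then $\delta_m\to0$. For $p\in U$, let $\Phi^m_p$ be a map showing that $B(p,\Lambda r_m)$ is flat. Its error is at most $\eta_2r_{m+1}$. By restriction, it is an $\eta_2$-chart at $(q,s)$ whenever $d(p,q)\le3r_m/\lambda$ and $r_{m+1}\le s\le r_m$.

Choose a maximal $r_m/\lambda$-separated subset of $U$. By \eqref{flat} and the choice of $N$, it splits into sets $Z^m_1,\dots,Z^m_N$, each $10r_m/\lambda$-separated. Let $\Omega^m_\nu$ be the union of the balls of radius $r_m/\lambda$ centered in $Z^m_1\cup\dots\cup Z^m_\nu$. For $k=mN+\nu$, with $0\le\nu\le N$, and $x\in U$, define
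\[
s_k(x)=\min\{r_m,\ r_{m+1}+\lambda\dist(x,\Omega^m_\nu)\}.
\]
This equals $r_m$ for $\nu=0$ and $r_{m+1}$ for $\nu=N$, so the definition is consistent. The functions $s_k$ are $\lambda$-Lipschitz, and $s_{k+1}\le s_k$.

Suppose that $a_j$ is a value of $s_j$ and that $a_{j+1}\le2a_j$, for all $j\ge k$. Then
\begin{equation}\label{sum}
\sum_{i\ge0}L^{2i}a_{k+i}\le Ma_k ,
\end{equation}
and the same holds for finite sequences. Indeed, the terms with $i<2N$ contribute at most $(2L^2)^{2N}a_k$. For the others, $a_{k+i}\le\delta^{\lfloor i/N\rfloor-1}a_k$. Since $L^{2N}\delta\le1/2$, they contribute at most $NL^{4N}a_k$.

\subsection{The construction of the coordinates}
Let $k=mN+\nu$ with $0\le\nu<N$. If $p\in U$ lies in $B(z,3r_m/\lambda)$ for some $z\in Z^m_{\nu+1}$, put $\phi^k_p=\Phi^m_z$. For the other $p\in U$, put $\phi^k_p=\Phi^m_p$. The error of each $\phi_p^k$ is at most $\theta\inf s_{k+1}$.

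Two points of the first kind that are $R''$-close for $s_k$ have the same chart. So the identity maps form an $R''$-cocycle on these points. Proposition \ref{glue}, with $I_2=\emptyset$, extends it to an $R'$-cocycle $(\sigma^k_{qp})$ on $U$, at scale $s_k$ and with constants $(A_1,\eta_1)$.

If $s_{k+1}(p)<s_k(p)$, then $\dist(p,Z^m_{\nu+1})<2r_m/\lambda$. Hence, for $p,q$ that are $R'$-close for $s_k$,
\begin{equation}\label{dichotomy}
\text{either $s_{k+1}=s_k$ at both $p$ and $q$,\quad or $\phi^k_p=\phi^k_q$ and $\sigma^k_{qp}=\id$.}
\end{equation}
It follows that $\sigma^k$ is also an $R'$-cocycle at scale $s_{k+1}$, with the same constants.

Apply Proposition \ref{glue} at scale $s_{k+1}$ to two copies of $U$, carrying $\sigma^k$ and $\sigma^{k+1}$. Let $E^k_p$ be the transition between the two copies of $p$. It is a $(C,\theta)$-transition from $\phi^{k+1}_p$ to $\phi^k_p$ at $(p,s_{k+1}(p))$. If $p$ and $q$ are $1$-close for $s_{k+1}$, two applications of \eqref{cocycle} give
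\begin{equation}\label{commute}
\sigma^k_{qp}E^k_p=E^k_q\sigma^{k+1}_{qp}\quad\text{on }B_c\big(\phi^{k+1}_p(p),s_{k+1}(p)\big).
\end{equation}

Fix $x\in U$ and put $e_k=\theta\sum_{i\ge0}L^{2i}s_{k+1+i}(x)$. Then $e_k=L^2e_{k+1}+\theta s_{k+1}(x)$, and $e_k\le M\theta s_{k+1}(x)$ by \eqref{sum}. By \eqref{trans}, $E^k_x$ maps $B_c(\phi_x^{k+1}(x),e_{k+1})$ into $B_c(\phi^k_x(x),e_k)$. By compactness we can choose points
\[
z_k(x)\in B_c(\phi^k_x(x),e_k)\qquad\text{with}\qquad z_k(x)=E^k_x(z_{k+1}(x))\quad\text{for all }k.
\]
On $U^k_p=U\cap B(p,s_k(p))$ define
\[
F^k_p(x)=\sigma^k_{px}(z_k(x)).
\]
The identities \eqref{cocycle} and \eqref{commute} give
\begin{equation}\label{change}
F^k_q=\sigma^k_{qp}F^k_p\ \text{ on }U^k_p\cap U^k_q,\qquad F^k_p=E^k_pF^{k+1}_p\ \text{ on }U^{k+1}_p .
\end{equation}
We also have
\begin{equation}\label{close}
d_c\big(F^k_p(x),\phi^k_p(x)\big)\le\theta's_{k+1}(x).
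\end{equation}
Indeed, in the first case of \eqref{dichotomy} the left side is at most $L^2e_k+\eta_1s_{k+1}(x)$, and in the second it is at most $e_k$.

Our atlas consists of the restrictions of the maps $F^0_p$ to $U\cap B(p,r_0/2)$. By \eqref{change} and \eqref{close}, its changes of coordinates are restrictions of the $\sigma^0_{qp}$ to sets on which they are biLipschitz. It remains to prove \eqref{holder}, openness and contractibility.

\subsection{The H\"older inequalities}
Let $x,y\in U\cap B(p,r_0/2)$ be distinct, and put $t=d(x,y)$. Choose $k$ with $s_{k+1}(x)\le t<s_k(x)$. Then $s_{k+1}(y)\le2t$, so \eqref{close} and \eqref{flat} give
\[
t/2L\le d_c\big(F^k_x(x),F^k_x(y)\big)\le2Lt .
\]
For $j<k$ we have $F^j_x=E^j_xF^{j+1}_x$ at $x$ and $y$. The two values of $F^{j+1}_x$ lie in the ball $B_c(\phi_x^{j+1}(x),2Ls_{j+1}(x))$, on which $E^j_x$ is $C$-biLipschitz for $\rho_{s_{j+1}(x)}$. Finally, $F^0_p=\sigma^0_{px}F^0_x$ at $x$ and $y$. Using \eqref{rholower} at level $k$, and \eqref{rho} at each change of level, we get
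\[
c'\,C^{-k-1}(t/r_0)^{\ell-1}t\le\rho_{r_0}\big(F^0_p(x),F^0_p(y)\big)\le2LC^{k+1}t ,
\]
with $c'>0$ depending only on $\G$ and $L$.

Let $m=\lfloor k/N\rfloor$, so that $t<r_m\le\delta^mr_0$. Since $C^{2N}\delta\le1$, we have $C^{k+1}\le C^N(r_0/t)^{1/2}$. If $\delta_m\to0$, then $k=o(\log(1/t))$ as $t\to0$. On bounded sets $\rho_{r_0}$ is comparable to the Euclidean distance, so \eqref{holder} follows in both cases. In particular, the charts are embeddings.

\subsection{The coordinates are open}

\begin{lem}\label{onto}
If the closed ball with center $x$ and radius $s_k(x)$ is a compact subset of $U$, then $F^k_x(U^k_x)$ contains $B_c(\phi^k_x(x),bs_k(x))$.
\end{lem}

\begin{proof}
Let $w_k$ be a point of this last ball, and put $y_k=x$. For $j\ge k$ we construct $y_j\in U$ and $w_j\in\G$ such that
\begin{equation}\label{wj}
d_c\big(w_j,\phi^j_{y_j}(y_j)\big)\le ba_j,\qquad\text{where }a_j=s_j(y_j).
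\end{equation}
Given $y_j$ and $w_j$, choose $y_{j+1}$ so that $\phi^j_{y_j}(y_{j+1})$ is within $\theta\inf s_{j+1}$ of $w_j$. Then $d(y_j,y_{j+1})\le2Lba_j$. By \eqref{sum}, applied to $a_k,\dots,a_j$, we have $d(x,y_{j+1})\le a_k/5$. So $y_{j+1}\in U$, and $a_{j+1}\le s_j(y_{j+1})\le2a_j$. Define $w_{j+1}$ by
\begin{equation}\label{recursion}
E^j_{y_{j+1}}(w_{j+1})=\sigma^j_{y_{j+1}y_j}(w_j).
\end{equation}
In both cases of \eqref{dichotomy}, the right side is within $3L^2\theta a_{j+1}$ of $\phi^j_{y_{j+1}}(y_{j+1})$. By Lemma \ref{basic}(ii), $w_{j+1}$ is within $\kappa(\theta)a_{j+1}$ of $\phi^{j+1}_{y_{j+1}}(y_{j+1})$. Since $\kappa(\theta)\le b$, this is \eqref{wj} for $j+1$.

By \eqref{sum}, the $y_j$ converge to a point $y\in U$ with $d(y,y_j)\le a_j/5$ for all $j$. By \eqref{change}, the points $v_j=F^j_{y_j}(y)$ satisfy the same recursion \eqref{recursion} as the $w_j$. Both $v_j$ and $w_j$ lie in $B_c(\phi^j_{y_j}(y_j),La_j)$. So the biLipschitz bounds and \eqref{rho} give
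\[
\rho_{a_j}(v_j,w_j)\le2^\ell C^2\rho_{a_{j+1}}(v_{j+1},w_{j+1}).
\]
Hence $\rho_{a_k}(v_k,w_k)\le(2^\ell C^2)^{j-k}\,2La_j$, which tends to $0$ by the choice of $\delta$. Thus $w_k=F^k_x(y)$.
\end{proof}

Let $x\in U\cap B(p,r_0/2)$ and let $k$ be large. By Lemma \ref{onto} and \eqref{close}, $F^k_x(U^k_x)$ is a neighborhood of $F^k_x(x)$. On $U^k_x$ we have
\[
F^0_p=\sigma^0_{px}E^0_x\cdots E^{k-1}_xF^k_x,
\]
and the transitions are homeomorphisms of $\G$. So the charts are open, and $U$ is an $n$-manifold. The same formula shows that $F^k_x$ is an embedding.

Finally, let $x$ lie in a compact set $K\subset U$ and let $t$ be small. Let $k$ be the last index with $4Lt\le bs_k(x)$. It is large, uniformly on $K$. Since $s_{k+1}(x)<4Lt/b$, the inequalities \eqref{close} and \eqref{flat} give
\[
d(x,y)/2L-t\le d_c\big(F^k_x(y),\phi^k_x(x)\big)\le2Ld(x,y)+t\qquad\text{for }y\in U^k_x .
\]
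The ball $B_c(\phi^k_x(x),3Lt)$ is contractible by dilations, and it lies in the image of $F^k_x$ by Lemma \ref{onto}. Its preimage is a contractible set that contains $B(x,t)$ and is contained in $B(x,9L^2t)$. This completes the proof of Theorem \ref{criterion}. \qed

\section{The case of biLipschitz homogeneous spaces}

In this section $X$ is locally compact and locally biLipschitz homogeneous.

\subsection{Getting uniform constants}
The category argument below is standard for homogeneous spaces; compare \cite{MNP} and \cite[Section 6]{LD1}.

\begin{lem}\label{baire}
For every compact $K\subset X$ there are $m\ge1$ and $r_K>0$ with the following property. For all $p,q\in K$, some $m$-biLipschitz bijection from a set containing $B(p,r_K)$ onto a set containing $B(q,r_K)$ sends $p$ to $q$.
\end{lem}

\begin{proof}
Fix a compact closed ball $\bar B(o,2a)$. Let $S_m$ be the set of $q\in\bar B(o,a)$ for which there is an $m$-biLipschitz embedding $f_q:\bar B(o,a/m)\to X$, with $f_q(o)=q$, whose image contains $B(q,a/m^2)$. The sets $S_m$, for $m\in\mathbb N$, cover $\bar B(o,a)$. They are closed by the Ascoli--Arzel\`a theorem; the condition on the image passes to the limit because the domain is compact. By Baire's theorem, one of them contains a nonempty open set $W$.

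For $p,q\in W$ use $f_qf_p^{-1}$. In general, cover $K$ by finitely many compact sets, each having an open neighborhood that is biLipschitz homeomorphic to an open subset of $W$, and compose with these homeomorphisms.
\end{proof}

\begin{prop}\label{onepoint}
Suppose that, for one point $o$ and some $\G$ and $L_0$, the balls $B(o,r)$ are $(L_0,\eps(r))$-flat, with $\eps(r)\to0$ as $r\to0$. Then Theorem \ref{criterion} applies to every relatively compact open set $U\subset X$, and gives \eqref{holder} for all $\alpha\in(0,1)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{baire} to $\overline U\cup\{o\}$. Let $f$ send $o$ to $q\in U$, let $r$ be small, and let $\phi$ show that $B(o,mr)$ is flat. On $B(q,r)$, the map $\phi f^{-1}$ satisfies \eqref{flat} with $L=mL_0$ and error $m\eps(mr)r$. A point of $B_c(\phi(o),r/2L)$ is within this error of some $\phi(x)$. Then $d(x,o)<r/m$, so $f(x)\in B(q,r)$. Thus $B(q,r)$ is $(L,m\eps(mr))$-flat.
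\end{proof}

\subsection{Getting an Ahlfors regular measure}
Assume now the hypotheses of Theorem \ref{main}. We use the density theorems of \cite[2.10.19]{Fed}. For a finite Borel measure $\mu$, let $\Theta(x)=\limsup_{r\to0}\mu(B(x,r))/r^n$. If $\Theta=0$ on a set of finite $\Hn$-measure, then that set is $\mu$-null. If $\Theta$ has a positive lower bound on a set, then that set has finite $\Hn$-measure. If $\mu$ is the restriction of $\Hn$ to a Borel set $S$, then $\Theta<\infty$ at $\Hn$-almost every point, and $\Theta=0$ at $\Hn$-almost every point outside $S$.

\begin{lem}\label{finite}
The measure $\Hn$ is locally finite.
\end{lem}

\begin{proof}
Let $K$ be a compact neighborhood of a point $o$, and take $m$ from Lemma \ref{baire}. Let $D(r)$ be the largest cardinality of an $r/m^3$-separated subset of $B(o,r)$. Every small closed ball of radius $r$ contained in $K$ contains $D(r/2m)$ closed balls of radius $r'=r/8m^5$, at mutual distances at least $r'$. If $D(r)\to\infty$ as $r\to0$, iterating this gives Cantor sets of arbitrarily large Hausdorff dimension, which contradicts $\sigma$-finiteness.

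So there are $D<\infty$ and $t_j\to0$ with $D(mt_j)\le D$. By Lemma \ref{baire}, a $t_j/m$-separated subset of a ball $B(z,t_j)$, with $z\in K$, has at most $D$ points. Let $Z_j$ be a maximal $t_j$-separated subset of $K$. After passing to a subsequence, the normalized counting measures on $Z_j$ converge weakly to a probability measure $\mu$ on $K$.

Let $p\in K$, let $q$ be an interior point of $K$, and let $r$ be small. The map of Lemma \ref{baire} sends $Z_j\cap B(p,r)$ to a $t_j/m$-separated subset of $B(q,mr)\subset K$. This subset is covered by the balls $B(z,t_j)$ with $z\in Z_j\cap B(q,mr+t_j)$. In the limit,
\[
\mu(B(p,r))\le D\,\mu(B(q,2mr)),\qquad\text{and so}\qquad\Theta(p)\le D(2m)^n\Theta(q).
\]
Since $\mu(K)=1$ and $\Hn$ is $\sigma$-finite, $\Theta(p)>0$ for some $p\in K$. Hence $\Theta$ has a positive lower bound on the interior of $K$, which therefore has finite $\Hn$-measure.
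\end{proof}

The space $X$ is separable, because $\Hn$ is $\sigma$-finite. Every compact set $K$ with nonempty interior has dimension $n$. Otherwise, by homogeneity, each point would have a closed neighborhood of smaller dimension, contradicting the countable sum theorem. It follows that $\Hn(K)>0$. It also follows that there is $w>0$ such that every continuous map from $K$ to an $(n-1)$-dimensional simplicial complex has a fiber of diameter at least $w$; that is, $K$ has positive Urysohn $(n-1)$-width. See \cite{HW} for these facts.

We need the following theorem, conjectured by Guth and proved by Liokumovich, Lishak, Nabutovsky and Rotman; see \cite{LLNR} and the short proof by Papasoglu \cite{Pap}. There is $c_n>0$ such that a compact metric space in which all balls of radius $r$ have Hausdorff $n$-content less than $c_nr^n$ has Urysohn $(n-1)$-width at most $r$.

\begin{lem}\label{ahlfors}
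For every compact $K\subset X$ there is $C_K$ such that
\[
C_K^{-1}r^n\le\Hn(B(p,r))\le C_Kr^n
\]
for all $p\in K$ and all $r\le1/C_K$.
\end{lem}

\begin{proof}
We may assume that $K$ has nonempty interior. For $p,q\in K$ and small $r$, Lemma \ref{baire} gives
\[
\Hn(B(p,r))\le m^n\,\Hn(B(q,mr)).
\]
Since $\Hn(K)>0$ and $\Hn$ is locally finite, some $q\in K$ has finite upper density. This gives the upper bound at every $p$. By the theorem just quoted, for each $r<w$ some ball of radius $r$ centered in $K$ has measure at least a fixed multiple of $r^n$. This gives the lower bound at every $q$.
\end{proof}

\subsection{The end of the proofs of Theorems \ref{main} and \ref{tangent}}

\begin{proof}[Proof of Theorem \ref{main}]
David and Le Donne \cite[Theorem 1.1]{DLD}, building on work of Bate \cite{Bat}, proved the following. A compact metric space of topological dimension $n$, with finite $\Hn$-measure and positive lower $n$-density almost everywhere, contains an $n$-rectifiable set of positive measure. By Lemmas \ref{finite} and \ref{ahlfors}, this applies to a small closed ball of $X$ whose bounding sphere is $\Hn$-null. By \cite[Lemma 4]{Kir}, we obtain a compact set $S\subset\R^n$ of positive measure and an $L_0$-biLipschitz embedding $g:S\to X$.

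Choose a Lebesgue density point $z$ of $S$ such that, at $o=g(z)$,
\[
\Hn\big(B(o,r)\setminus g(S)\big)/r^n\to0\qquad\text{as }r\to0 .
\]
By the lower bound in Lemma \ref{ahlfors}, there is $\omega(r)\to0$ such that every $x\in B(o,r)$ is within $\omega(r)r$ of $g(S)$. Let $x'$ be a nearest point of $g(S)$, and put $\phi(x)=g^{-1}(x')$. Then $\phi$ satisfies \eqref{flat} with constant $L_0$ and error $2L_0\omega(r)r$. Its image contains all points of $S$ at distance less than $r/L_0$ from $z$. Since $z$ is a density point, $B(o,r)$ is $(L_0,\eps(r))$-flat for $\G=\R^n$, with $\eps(r)\to0$. The theorem now follows from Proposition \ref{onepoint} and Lemma \ref{ahlfors}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tangent}]
In case (a), composing the Gromov--Hausdorff approximations with the biLipschitz map onto the Carnot group gives the hypothesis of Proposition \ref{onepoint}.

In case (b) we may assume that $X$ is not a point. Le Donne \cite[Theorem 1.4]{LD3} proved that, in a geodesic space with a doubling measure, the tangent is a sub-Finsler Carnot group at almost every point where it is unique. At such a point the rescaled spaces converge to this tangent, by Gromov's compactness theorem. Its distance is biLipschitz equivalent to $d_c$, so case (a) applies.
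\end{proof}

\end{document}
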